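# Minkowski content of SLE cut points, SLE double points and CLE pivotal points

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa'\in(4,8)$ we prove that the cut points and double points of $\mathrm{SLE}_{\kappa'}$, and the pivotal points of $\mathrm{CLE}_{\kappa'}$, almost surely have non-trivial Minkowski content. This was known only for $\kappa'=6$. The content satisfies a Frostman bound that is sharp up to logarithms. Up to a constant, it is the only local, conformally covariant, locally finite measure on these sets, with no moment assumption. The results follow from a theorem on intersecting flow lines of the Gaussian free field, whose proof needs no two-point Green's function.

## 1. Introduction

### Previous results

Let $\kappa'\in(4,8)$. Miller and Wu [MW] proved that the cut points and the double points of $\mathrm{SLE}_{\kappa'}$ have dimensions
$$d_{\rm cut}=3-\frac{3\kappa'}8,\qquad d_{\rm piv}=2-\frac{(12-\kappa')(4+\kappa')}{8\kappa'}.$$
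Cai and Li [CL] used Liouville quantum gravity (LQG) to construct natural measures on cut points and on CLE pivotal points. They asked whether the Minkowski contents exist, and whether their measures have finite energy. Kavvadias, Miller and Schoug [KMS] proved moment bounds for the cut point measure.

Minkowski content is known to exist for the SLE curve (Lawler–Rezaei [LR]), for its boundary touching points (Lawler, Zhan; see [Z4]), and for CLE carpets and gaskets (Miller–Yuan [MY]). For cut, double and pivotal points it was, to my knowledge, known only at $\kappa'=6$, through the link with Brownian motion [HLLS, HLS].

For general $\kappa'$, Zhan obtained one-point Green's functions for two SLE curves approaching a point [Z1, Z2] and for cut points [Z3]. He states the Minkowski content of double points as the long-term goal of that work [Z2], and identifies a two-point Green's function as the missing step.

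### New results

Write $B(z,r)$ for the closed disc. For $Y\subset\mathbb C$ put
$$m^Y_\varepsilon(dz)=\varepsilon^{d-2}\mathbf 1\{\operatorname{dist}(z,Y)\le\varepsilon\}\,dz .$$
Call $Y$ **regular of dimension $d$** if each point of $Y$ has an open neighbourhood $O$, with $Y\cap O$ closed in $O$, such that:

- as $\varepsilon\to0$, $m^Y_\varepsilon$ converges vaguely on $O$ to a measure $\nu_Y$;
- the support of $\nu_Y$ in $O$ is all of $Y\cap O$;
- $\nu_Y(O\cap B(z,r))\le Cr^d\log^2(1/r)$ for some $C$, all $z$ and all $r<1/2$.

The last bound gives finite $s$-energy on compact sets for all $s<d$. Regularity is local. It is conformally invariant, with $\nu_{\varphi(Y)}=\varphi_*(|\varphi'|^d\nu_Y)$, because on small discs a conformal map is a similarity composed with a $(1+o(1))$-bi-Lipschitz map.

**Theorem 1.** Let $\kappa'\in(4,8)$ and let $D\subsetneq\mathbb C$ be simply connected. The following hold almost surely.

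(a) For a chordal $\mathrm{SLE}_{\kappa'}$ curve $\eta'$, the set $Y$ of cut points in $D$ (the intersection of its left and right boundaries) is regular of dimension $d_{\rm cut}$. For $F\in C_c(D)$, also $m_\varepsilon^Y(F)\to\nu_Y(F)$ in every $L^p$, $p<\infty$.

(b) For all disjoint open time intervals $I,I'$, the set $\eta'(I)\cap\eta'(I')\cap D$ is regular of dimension $d_{\rm piv}$.

(c) For all distinct loops $\mathcal L,\mathcal L'$ of a nested $\mathrm{CLE}_{\kappa'}$ in $D$, the set $\mathcal L\cap\mathcal L'\cap D$ is regular of dimension $d_{\rm piv}$. So is $\mathcal L(I)\cap\mathcal L(I')\cap D$ for disjoint open parameter intervals $I,I'$.

All three statements come from one model. Fix $\kappa\in(0,4)$ and $\rho\in(-2,\kappa/2-2)$, and set
$$u=\frac{2\rho+12-\kappa}{\kappa},\quad \lambda=\frac{u(\rho+2)}2,\quad a=u+\lambda,\quad \alpha=\frac{u(2\rho+4+\kappa)}8,\quad d=2-\alpha .$$
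Then $a>1$, $0<\lambda<2$ and $0<\alpha<2$.

Under $\mathbf P$, let $\eta_1$ be an $\mathrm{SLE}_\kappa(\rho+2)$ in $\mathbb H$ from $0$ to $\infty$ with force point $0^+$. Given $\eta_1$, let $\eta_2$ be an $\mathrm{SLE}_\kappa(\rho)$ from $0$ to $\infty$ in the domain to its right, with force point $0^-$. This is a pair of flow lines with an arbitrary nonzero angle gap that permits intersection. Put $X=\eta_1\cap\eta_2$ and
$$G(z)=(\operatorname{Im}z)^{-\alpha}(\sin\arg z)^a .$$

**Theorem 2.** Almost surely $X$ is regular of dimension $d$. Writing $\nu=\nu_X$, we have $m^X_\varepsilon(F)\to\nu(F)$ in every $L^p$, $p<\infty$, for $F\in C_c(\mathbb C)$. There are $\hat c,c>0$ such that $\mathbf E\nu(dz)=\hat c\,G(z)\,dz$ and
$$\mathbf P(\operatorname{dist}(z,X)\le\varepsilon)=\hat c\,\varepsilon^\alpha G(z)\big(1+O((\varepsilon/\operatorname{Im}z)^c)\big),\qquad \varepsilon\le c\operatorname{Im}z .$$

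A **rule** is a measurable assignment, to each ordered pair of oriented embedded open arcs $(\gamma_1,\gamma_2)$, of a $[0,\infty]$-valued Borel measure $\mu$ on $\gamma_1\cap\gamma_2$ with two properties:

- passing to open subarcs restricts $\mu$ to their intersection;
- a map $\varphi$ conformal near the arcs changes $\mu$ to $\varphi_*(|\varphi'|^d\mu)$.

Minkowski content, restricted to the points near which the intersection is regular, is a rule. So is $\mu_\infty$, which gives infinite mass to every intersection point.

**Theorem 3.** Evaluate a rule $\mu$ on $(\eta_1,\eta_2)$. Either a.s. $\mu=c\nu$ for a deterministic $c\in[0,\infty)$, or a.s. $\mu$ is infinite on every open set meeting $X$. The same holds for the sets in Theorem 1, where the arcs are the two outer boundaries that meet at the point.

**Corollary 4.** The natural measures of [CL] on cut points and pivotal points are deterministic multiples of Minkowski content. They have finite $s$-energy on compact subsets of the sets in Theorem 1, for every $s$ below the dimension.

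### Method

The pair regenerates at each point of $X$, as in the bead decompositions of Virág [V] and Dubédat [D]. A one-point estimate therefore computes the expected future content, which is a potential in the sense of Lawler–Sheffield [LS]. Our one-point estimate adapts the Koebe comparison of [LR].

The main new step is Lemma 9. Since $a>1$, the expected future content within distance $\delta$ of the *entire past* is $O(\delta^d\log(1/\delta))$, provided only that the uniformizing map is Hölder at the tip. This bound replaces all two-point estimates.

The constants $c,C>0$ depend on $\kappa,\rho$, and in Section 5 also on the rules. They may change from line to line.

## 2. Preliminaries and regeneration

### Flow lines

Let $\ell=\pi/\sqrt\kappa$ and $w_1\le v\le w_2$. Let $h$ be a Gaussian free field on $\mathbb H$ with boundary values $-\ell,\ \ell,\ (\rho+1)\ell,\ (\rho+3)\ell$ on the four successive intervals. Let $\eta_1$ be the flow line of $h$ from $w_1$, and $\eta_2$ the flow line of $h-(\rho+2)\ell$ from $w_2$. Each is parametrized by its own capacity. Call their law $\mathbf P_{w_1,v,w_2}$.

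We use the following facts from imaginary geometry [MS1, Theorems 1.1–1.5 and §§6–7].

**(F1)** The curves are simple and transient. The curve $\eta_1$ is an $\mathrm{SLE}_\kappa(\rho,2)$ with force points $(v,w_2)$, and $\eta_2$ is an $\mathrm{SLE}_\kappa(\rho,2)$ with force points $(v,w_1)$. The family of laws is covariant under scaling and translation.

**(F2)** If $v=w_2$, then given $\eta_1$, the curve $\eta_2$ is an $\mathrm{SLE}_\kappa(\rho)$ to the right of $\eta_1$, with force point $w_2^-$. It hits $\eta_1$ in an unbounded set, and both curves visit $X$ in the same order. In particular $\mathbf P=\mathbf P_{0,0,0}$.

**(F3)** Let $\mathcal F_{s,t}$ be generated by $\eta_1|_{[0,s]}$ and $\eta_2|_{[0,t]}$. Let $g$ be the hydrodynamically normalized map from their unbounded complementary component onto $\mathbb H$. Given $\mathcal F_{s,t}$, the images of the remaining curves have law $\mathbf P_{W_1,V,W_2}$. Here $W_1,W_2$ are the images of the tips, and $V$ is the current position of the force point of weight $\rho$. The same holds if one curve is run to a stopping time.

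For $z\in\mathbb H$ and $p\in\mathbb R$, let $Y=\operatorname{Im}g(z)$ and
$$N^p(z)=|g'(z)|^{p(\kappa p+2\kappa-8)/8}\,Y^{\kappa p^2/8}\,|g(z)-W_1|^{-p}|g(z)-V|^{-p\rho/2}|g(z)-W_2|^{-p}. \tag{1}$$
When $\eta_i$ is grown, Itô's formula gives
$$dN^p/N^p=p\sqrt\kappa\,\operatorname{Re}\big[(g(z)-W_i)^{-1}\big]\,dB$$
until $z$ is swallowed. These are the local martingales of Schramm and Wilson [SW].

We also use a classical consequence of the Jacobi polynomial expansion [KT, §15.13].

**(J)** For $A_0,A_1>0$, consider
$$dJ=\tfrac12\big(A_0(1-J)-A_1J\big)ds+\sqrt{J(1-J)}\,dB .$$
Its transition density with respect to $\mathrm{Beta}(A_0,A_1)$ is $1+O(e^{-cs})$, uniformly in both endpoints, for $s$ bounded away from $0$. Via $J=\sin^2(\theta/2)$, the same holds for $d\theta=A\cot\theta\,ds+dB$ with $A>1/2$. The stationary density of $\theta$ is proportional to $\sin^{2A}\theta$.

### Stopping points

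Work under $\mathbf P_{0,v,v}$ with $v\ge0$. Let $\preceq$ be the order on $X$, and let $t_i(x)$ be the time at which $\eta_i$ visits $x$.

A **stopping point** is a random $x\in X\cup\{\infty\}$ such that $\{t_1(x)<s,\ t_2(x)<t\}\in\mathcal F_{s,t}$ for all $s,t$. Let $\mathcal F_x$ consist of the events whose intersection with this event lies in $\mathcal F_{s,t}$ for all $s,t$. Since the two visiting orders agree, the first point of $X$ in a closed set is a stopping point. For stopping points $x,x'$ and $E\in\mathcal F_{x'}$, we have $E\cap\{x'\preceq x\}\in\mathcal F_x$.

Let $H_x$ be the unbounded complementary component of the two curves stopped at $x$, and let $g_x$ be its normalized map. Let $f_x:\mathbb H\to H_x$ be the inverse of $g_x-g_x(x)$. It is continuous at $0$, with $f_x(0)=x$.

**Lemma 5 (regeneration).** Let $x$ be a stopping point. Given $\mathcal F_x$, on $\{x\ne\infty\}$, the images under $f_x^{-1}$ of the curves after $x$ have law $\mathbf P$.

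*Proof.* Round $t_1(x),t_2(x)$ strictly up to multiples $s_n,t_n$ of $2^{-n}$. By (F3), given $\mathcal F_x$ and the curves up to these times, the image of the rest of $\eta_1$ is an $\mathrm{SLE}_\kappa(\rho,2)$.

The hull added between $x$ and $(s_n,t_n)$ shrinks to the prime end $x$. So the initial spread $\delta_n=W_2-W_1$ tends to $0$. For the same reason, the Loewner chains of these images converge to the chain of the $g_x$-image of $\eta_1$ after $x$.

Along such an $\mathrm{SLE}_\kappa(\rho,2)$, the gap $W_2-V$ is non-increasing and $dW_1=\sqrt\kappa\,dB-\frac\rho2dV-dW_2$. With $\Delta=V-W_1$ we get, uniformly in time,
$$\Delta=(\rho+4)\int\frac{ds}{\Delta}-\sqrt\kappa B+O(\delta_n),\qquad W_1-W_1(0)=\sqrt\kappa B-(\rho+2)\int\frac{ds}\Delta+O(\delta_n).$$
Since $1/\Delta$ is decreasing in $\Delta$, both processes stay within $O(\delta_n)$ of the solution without error terms. That solution drives $\mathrm{SLE}_\kappa(\rho+2)$. This identifies the conditional law of the first curve.

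Given all of $\eta_1$, the time $t_2(x)$ is a stopping time for $\eta_2$ at which its tip is at its force point. The strong Markov property in (F2) identifies the conditional law of the second curve. ∎

## 3. The one-point estimate

Fix a rule $\mu$, and consider only its restriction to $\mathbb H$. Call it **nonzero** if $\mathbf P(\mu\neq0)>0$.

For $U\subset\mathbb H$ and $v,b>0$ let
$$q_v(U,b)=\mathbf E_{0,v,v}\big[1\wedge(\mu(U)/b)\big].$$
Changing $b$ by a factor $1+O(r)$ changes $q_v$ by a factor $1+O(r)$. Write $U^{+r}$ for the $r$-neighbourhood of $U$ in $\mathbb H$.

**Lemma 6.** Let $U\subset B(0,R)\cap\mathbb H$.

(i) $q_v(U,b)\le C(R/v)^\lambda$.

(ii) If $R\ge C$ and $v,v'\ge R^8$, then
$$v^\lambda q_v(U,b)\le(1+CR^{-c})\,v'^\lambda q_{v'}(U^{+C/R^2},b).$$

(iii) If $\mu$ is nonzero and $U$ is a disc, then $q_v(U,b)>0$.

*Proof.* Grow only $\eta_2$, so that $W_1=g(0)$. Put
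$$\Lambda=\frac{V-W_1}{g'(0)},\qquad J=\frac{V-W_1}{W_2-W_1}.$$
Initially $\Lambda=v$ and $J=1$. Schwarz reflection and Koebe's theorem give $\Lambda\le\operatorname{dist}(0,\eta_2[0,t])\le4\Lambda$.

The process $\Lambda^{-\lambda}J^u$ is the local martingale of [SW] that changes the weight at $0$ from $2$ to $2-\kappa u$. Let $\mathbf E^*$ denote expectation under the weighted law. Use the time $s=\log(v/\Lambda)$, for which
$$ds=\frac{2J\,dt}{(1-J)(W_2-W_1)^2}.$$
Itô's formula gives
$$dJ=\tfrac12\big((\rho+6)(1-J)-(\rho+2)J\big)ds+\sqrt{\kappa J(1-J)/2}\;dB .$$
Up to a linear time change this is (J), with $A_0=u+1$ and $A_1=2(\rho+2)/\kappa$. So $J$ never hits $0$, and every value of $s$ is reached. Also $J^{-u}$ is integrable under the stationary law $\varpi$.

Let $10R\le L\le v$, and stop when $\Lambda=L$. If this never happens, then $\eta_2$ avoids $U$. Otherwise the map $\varphi=(g-g(0))/g'(0)$ sends the marked points to $(0,L,L/J)$. On $B(0,3R)$ it satisfies $|\varphi(z)-z|\le CR^2/L$ and $|\varphi'-1|\le CR/L$. By (F3) and the two properties of a rule,
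$$v^\lambda q_v(U,b)=(1+O(R/L))\,L^\lambda\,\mathbf E^*\Big[J^{-u}\,\mathbf E_{0,L,L/J}\big[1\wedge(\mu(\varphi(U))/b)\big]\Big].$$
Taking $L=10R$ and using (J) proves (i) when $v\ge eL$. For smaller $v$, (i) is trivial.

For (ii) take $L=R^4$, and define
$$I(U)=L^\lambda\int j^{-u}\,\mathbf E_{0,L,L/j}[1\wedge(\mu(U)/b)]\,\varpi(dj).$$
By (J), for all $v\ge R^8$ and $U\subset B(0,2R)$,
$$v^\lambda q_v(U,b)\le(1+CR^{-c})\,I(U^{+C/R^2}),\qquad I(U)\le(1+CR^{-c})\,v^\lambda q_v(U^{+C/R^2},b).$$
Combining these gives (ii).

For (iii), $\eta_1$ enters any given disc with positive probability. Given $\eta_1$, the curve $\eta_2$ hits any given subarc of it with positive probability; otherwise, by scaling, $\mathrm{SLE}_\kappa(\rho)$ would not hit the boundary at all. So with positive probability $X$ meets a disc inside the interior of $U$. Apply Lemma 5 at the first such point. By scaling, $\mathbf P(\mu(B(0,r))>0)$ does not depend on $r$. Hence, with positive probability, the measure of the regenerated pair charges every neighbourhood of $0$. ∎

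**Proposition 7.** There is $c_\mu\in[0,\infty)$, positive if $\mu$ is nonzero, such that for $\varepsilon\le c\operatorname{Im}z$,
$$\mathbf E\big[1\wedge\varepsilon^{-d}\mu(B(z,\varepsilon))\big]=\varepsilon^\alpha G(z)\big(c_\mu+O((\varepsilon/\operatorname{Im}z)^c)\big).$$

For $\mu=\mu_\infty$ this is the hitting estimate in Theorem 2, with $\hat c=c_{\mu_\infty}$.

*Proof.* **Step 1: the weighted diffusion.** Grow only $\eta_1$, so that $V=W_2$. Put
$$\Upsilon=Y/|g'(z)|,\qquad\theta=\arg(g(z)-W_1),\qquad\omega=\pi-\arg(g(z)-V).$$
Then $N^u(z)=\Upsilon^{-\alpha}\sin^u\theta\,\sin^\lambda\omega$, with initial value $G(z)$. Weight by this local martingale, and call the new law $\mathbf P^*$. In the time $s$ defined by $\Upsilon=e^{-4s/\kappa}\operatorname{Im}z$,
$$d\theta=\Big(\frac{\rho+6}\kappa\cot\theta+\frac{\rho+2}\kappa\cot(\theta+\omega)\Big)ds+dB,\qquad d\omega=\frac2\kappa\big(\cot(\theta+\omega)-\cot\theta\big)ds .$$
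Here $0<\theta<\theta+\omega\le\pi$. Since $\sin\theta\sin(\theta+\omega)\le\cos^2(\omega/2)$, we have $d\omega/ds\le-\frac4\kappa\tan(\omega/2)$. Therefore
$$\sin(\omega/2)\le(\Upsilon/\operatorname{Im}z)^{1/2}. \tag{2}$$

Let $\tilde\theta$ solve $d\tilde\theta=\frac{2\rho+8}\kappa\cot\tilde\theta\,ds+dB$ with $\tilde\theta_0=\theta_0$, and let $\Pi$ be its stationary law. The drift of $\theta+\omega$ is $\frac{\rho+4}\kappa(\cot\theta+\cot(\theta+\omega))$. Since $\cot$ is decreasing, comparison gives
$$\theta\le\tilde\theta\le\theta+\omega. \tag{3}$$
Thus $\theta$ never hits $\pi$. It never hits $0$ either, since $(\rho+6)/\kappa>1/2$ and $\omega\le\omega_0<\pi$. So every value of $s$ is reached under $\mathbf P^*$.

By (2), $\omega\le\pi/4$ after a deterministic time $s_0$. From then on, while $\theta<\pi/4$, its drift is at least $A\cot\theta\ge4A\cot4\theta$, where $A=(\rho+6)/\kappa=(u+1)/2$. So $\theta$ dominates a diffusion on $(0,\pi/4)$ with drift $4A\cot4\theta$. Apply (J) to that diffusion and to $\tilde\theta$. For $s\ge s_0+1$ we obtain
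$$\mathbf P^*(\sin\theta_s\le r)+\mathbf P^*(\sin\tilde\theta_s\le r)\le Cr^{u+2}. \tag{4}$$

**Step 2: an upper bound.** Let $w(z,\varepsilon)$ be the expectation in the proposition divided by $\varepsilon^\alpha G(z)$. For large $K$, stop when $\Upsilon=K\varepsilon$. The curve cannot meet $B(z,\varepsilon)$ before this time.

The map $(g-W_1)/Y$ sends $z$ to $\zeta=\cot\theta+i$ and the force point to $v=\cot\theta+\cot\omega$. It sends $B(z,\varepsilon)$ to a set $U$ lying between the discs $B(\zeta,K^{-1}\pm CK^{-2})$. Hence
$$w(z,\varepsilon)=(1+O(1/K))\,K^\alpha\,\mathbf E^*\big[\sin^{-u}\theta\,\sin^{-\lambda}\omega\;q_v(U,K^{-d})\big]. \tag{5}$$
We have $1/\sin\omega=|\zeta-v|\le|\zeta|+v$. Lemma 6(i) gives $q_v\le C(1\wedge|\zeta|/v)^\lambda$. So the integrand in (5) is at most $C\sin^{-a}\theta$. Since $a<u+2$, a fixed choice of $K$ and (4) give $w\le C$ for $\varepsilon\le c\operatorname{Im}z$.

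**Step 3: convergence.** Fix $m\ge1$ with $m(2-\lambda)\ge\alpha+1$. Let $R=K^m$, and assume $\varepsilon/\operatorname{Im}z\le R^{-20}$. By (4), the event $\{\sin\tilde\theta<2/R\}$ contributes at most $CK^\alpha R^{\lambda-2}\le C/K$ to (5).

By (2), $\omega\le R^{-9}$. So on the complementary event, (3) gives
$$v\ge R^8,\qquad v\sin\omega=1+O(1/R),\qquad \frac{\sin\theta}{\sin\tilde\theta}=1+O(1/R),\qquad|\cot\theta-\cot\tilde\theta|\le R^{-2}.$$
Define an increasing function, which does not depend on $z$ or $\varepsilon$:
$$\Psi(r)=R^{8\lambda}\int_{\sin\vartheta\ge2/R}\sin^{-u}\vartheta\;q_{R^8}\big(B(\cot\vartheta+i,r),K^{-d}\big)\,\Pi(d\vartheta).$$
Lemma 6(ii), and (J) applied to $\tilde\theta$, give a constant $C_1$ such that
$$w\le(1+CK^{-c})K^\alpha\,\Psi(K^{-1}+C_1K^{-2})+C/K .$$
Now stop instead at $\Upsilon=K'\varepsilon$, with $K'=K-4C_1$ and the same $R$. The same argument gives
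$$w\ge(1-CK^{-c})K^\alpha\,\Psi(K'^{-1}-C_1K'^{-2}).$$
For large $K$, the argument of $\Psi$ in the lower bound exceeds the one in the upper bound. Thus any two values of $w$ with $\varepsilon/\operatorname{Im}z\le K^{-20m}$ differ by at most $CK^{-c}$. This proves convergence with a power rate.

If $\mu$ is nonzero, the lower bound for one large $K$ and Lemma 6(iii) give $c_\mu>0$. ∎

## 4. The expected future content near the past

From now on we work under $\mathbf P$. Put
$$p=\frac8\kappa-2>0,\qquad\sigma=\frac{p(2\rho+4+\kappa)}4>0,\qquad\beta=\frac{\sigma}{3+\sigma}.$$
For $j\ge1$, call $x\in X$ **$j$-bad** if
$$|f_x(i2^{-j})|\le4\quad\text{and}\quad 2^{-j}|f_x'(i2^{-j})|>2^{-\beta j}.$$

**Lemma 8.** For every stopping point $x$, we have $\mathbf P(x\text{ is }j\text{-bad})\le C2^{-\beta j}$.

*Proof.* For this $p$, the derivative factor in (1) disappears. The remaining expression is homogeneous of degree $-\sigma$, and its initial value is at most $(\operatorname{Im}z)^{-\sigma}$.

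Let $N(z,r)$ be the value of $N^p(z)$ when each curve is stopped on first hitting $B(z,r/8)$. Set it to zero if one curve never hits this disc, or if $z$ has been swallowed. Grow first $\eta_1$ and then $\eta_2$. The supermartingale inequality gives
$$\mathbf EN(z,r)\le(\operatorname{Im}z)^{-\sigma}. \tag{6}$$

By Proposition 7, $X$ meets $B(i,1/200)$ with positive probability. By countable additivity, there are a disc $D_0\subset B(i,1/100)$ and a number $L$ such that the following event $E_0$ has positive probability. For some $x'\in X\cap B(i,1/200)$, the hull $\mathbb H\setminus H_{x'}$ lies in $B(0,L)$, we have $D_0\subset H_{x'}$, and $\operatorname{Im}g_{x'}\ge1/L$ on $D_0$.

Put $y=2^{-j}$. For dyadic $r$, let $E_r\in\mathcal F_x$ be the event that $|f_x(iy)|\le4$ and $r\le y|f_x'(iy)|<2r$. By Koebe's theorem it is empty unless $r\le8$.

Suppose that $E_r$ occurs, and that the regenerated pair, scaled by $1/y$, lies in $E_0$. By distortion, $f_x(yD_0)$ has area at least $cr^2$. Each $z$ in this set satisfies
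$$|z|\le5,\qquad \operatorname{dist}(z,\partial H_x)\ge r/4,\qquad |z-f_x(yx')|\le r/8 .$$
So both curves first hit $B(z,r/8)$ after $x$, and no later than $f_x(yx')$. At those times, $Y$ and the three distances in (1) lie in $[y/L,CLy]$. Hence $N(z,r)\ge cy^{-\sigma}$.

Integrate (6) over $\{|z|\le5,\ \operatorname{Im}z\ge r/4\}$ and use Lemma 5. This gives
$$r^2y^{-\sigma}\,\mathbf P(E_r)\le Cr^{-\sigma}.$$
Summing over dyadic $r\ge y^\beta/2$ bounds the probability by $Cy^{\sigma-\beta(2+\sigma)}=Cy^\beta$. ∎

Call $x$ **$k$-good** if $|x|\le3$ and $x$ is not $j$-bad for any $j\ge k$. In a finite family of stopping points, the first $j$-bad one is again a stopping point. So for any finite family, whatever its size,
$$\mathbf P\big(\text{some member in }B(0,3)\text{ is not }k\text{-good}\big)\le C2^{-\beta k}. \tag{7}$$

We always take $k$ larger than a suitable constant. A $k$-good point then satisfies
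$$2^{-j}|f_x'(i2^{-j})|\le2^{-\beta j},\qquad|f_x(i2^{-j})-x|\le C2^{-\beta j}\qquad(j\ge k). \tag{8}$$
Indeed, the first bound holds for all large $j$, because $f_x(i2^{-j})\to x$. If it holds for all indices above $j$, distortion gives the second bound at $j$. Then $|f_x(i2^{-j})|\le4$, which gives the first bound at $j$.

Let $\mathcal N_\varepsilon(A)$ be the number of closed squares of the grid $\varepsilon\mathbb Z^2$ that meet $A$. For a stopping point $x$ define
$$L_\delta=\{w\in H_x:\ |w|\le3,\ \operatorname{dist}(w,\partial H_x)\le\delta\},\qquad G_x(w)=|g_x'(w)|^\alpha\,G(f_x^{-1}(w)).$$

**Lemma 9.** On the event that $x$ is $k$-good, for $0<\varepsilon\le\delta\le6$,
$$\varepsilon^d\,\mathbf E[\mathcal N_\varepsilon(X\cap L_\delta)\mid\mathcal F_x]+\int_{L_\delta}G_x\le C\delta^d(k+|\log\delta|).$$

*Proof.* Tile $\mathbb H$ by Whitney squares $Q$ with centres $z_Q$. Take the sides comparable to $\operatorname{Im}z_Q$, and small enough for Proposition 7 to apply. Put $S_Q=\sin\arg z_Q$ and $r_Q=\operatorname{diam}f_x(Q)$.

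Cut $Q$ into $n^2$ equal squares, with $n=\lceil r_Q/\varepsilon\rceil$. Each has image of diameter $O(\varepsilon)$. By Lemma 5 and Proposition 7, each image meets $X$ with conditional probability at most $Cn^{-\alpha}S_Q^a$. Also $\int_{f_x(Q)}G_x=\int_Q|f_x'|^dG\le Cr_Q^dS_Q^a$. So the contribution of $Q$ to the left side of the lemma is at most
$$CS_Q^a(\varepsilon^d+r_Q^d). \tag{9}$$

Only squares whose image meets $L_\delta$ matter. They have $r_Q\le C\delta$, so (9) is at most $C\delta^dS_Q^a$. They also have $\operatorname{Im}z_Q\le C$, since $\operatorname{Im}f_x(z)\ge\operatorname{Im}z$.

Say that $Q$ has *level* $j$ if $2^{-j-1}<|z_Q|\le2^{-j}$. Each level has $O(2^n)$ squares with $S_Q\asymp2^{-n}$. Since $a>1$,
$$\sum_{Q\text{ of level }j,\ S_Q\le s}S_Q^a\le Cs^{a-1}. \tag{10}$$
Let $j_\delta=k+\lceil\frac2\beta\log_2^+(1/\delta)\rceil$, and define $j_\varepsilon\ge j_\delta$ in the same way. We split the squares into four classes.

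1. At levels $j<0$ we have $S_Q\le C2^j$. By (10), these squares contribute $O(\delta^d)$.
2. The levels $0\le j\le j_\delta$ contribute $O(\delta^dj_\delta)$.
3. The squares of level $j>j_\delta$ with $S_Q\le2^{-\beta j/4}$ contribute $O(\delta^d)$, again by (10).
4. The remaining squares have level $j>j_\delta$ and $S_Q>2^{-\beta j/4}$.

For the fourth class, (8) and Koebe's growth theorem give
$$f_x(Q)\subset B(x,CS_Q^{-2}2^{-\beta j})\subset B(x,C2^{-\beta j/2}).$$
So their terms $S_Q^ar_Q^d$ sum to $O(\delta^d)$. Their terms $S_Q^a\varepsilon^d$ with $j\le j_\varepsilon$ sum to at most $C\varepsilon^d(1+\log(\delta/\varepsilon))\le C\delta^d$. The images of all those with $j>j_\varepsilon$ lie in $B(x,C\varepsilon)$, so together they add only $O(1)$ to $\mathcal N_\varepsilon$. ∎

**Lemma 10.** For a disc $B\subset B(0,3)$ of radius $\delta\ge\varepsilon$,
$$\mathbf P\big(\varepsilon^d\mathcal N_\varepsilon(X\cap B)>C\delta^dk(k+|\log\delta|)\big)\le Ce^{-ck}.$$

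*Proof.* We use Khasminskii's moment argument. For each grid square $Q$, let $x_Q$ be the first point of $X$ in $Q\cap B$. Let $n$ count the squares for which $x_Q$ is $k$-good. By (7), $n=\mathcal N_\varepsilon(X\cap B)$ except with probability $C2^{-\beta k}$.

Let $x\in B$ be a $k$-good stopping point. The later points of $X\cap B$ lie in $L_{2\delta}$. By Lemma 9, the conditional expected number of $Q$ with $x\preceq x_Q\ne\infty$ is at most
$$T=C(\delta/\varepsilon)^d(k+|\log\delta|).$$
Applying this at the first $k$-good $x_Q$ gives $\mathbf En\le T$. Now order each $m$-tuple of good squares by $\preceq$ and condition successively. This gives $\mathbf En^m\le m!\,T^m$. Hence $\mathbf Ee^{n/(2T)}\le2$, and Markov's inequality finishes the proof. ∎

## 5. Convergence and uniqueness

For a nonzero rule $\mu$ define
$$M^\mu_\varepsilon(F)=c_\mu^{-1}\varepsilon^{-\alpha}\int F(z)\big(1\wedge\varepsilon^{-d}\mu(B(z,\varepsilon))\big)\,dz .$$
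Thus $m^X_\varepsilon=\hat c\,M_\varepsilon^{\mu_\infty}$.

**Proposition 11.** Let $\mu,\mu'$ be nonzero rules, and let $|F|\le1$ be supported in $B(0,1)$. For small $\varepsilon$ and $\varepsilon'\in[\varepsilon/2,\varepsilon]$,
$$\mathbf E\big[(M^\mu_\varepsilon(F)-M^{\mu'}_{\varepsilon'}(F))^2\big]\le C\varepsilon^c .$$

*Proof.* For $b\in(0,1)$, let $x(z,b)$ be the $\preceq$-infimum of the points $x\in X$ with
$$\mu\big(B(z,\varepsilon)\cap\{x'\preceq x\}\big)>b\varepsilon^d .$$
When finite, it lies in $B(z,\varepsilon)$. It is visited strictly before the times $(s,t)$ exactly when $\mu(B(z,\varepsilon)\cap\eta_1(0,s)\cap\eta_2(0,t))>b\varepsilon^d$. By locality it is therefore a stopping point. Moreover,
$$1\wedge\varepsilon^{-d}\mu(B(z,\varepsilon))=\int_0^1\mathbf 1\{x(z,b)\ne\infty\}\,db .$$

Place mass $c_\mu^{-1}\varepsilon^{-\alpha}F(z)\,dz\,db$ at each finite $x(z,b)$. Subtract the corresponding measure for $(\mu',\varepsilon')$. The result is a signed measure $A$ on $X$, and we must bound $\mathbf E[A(X)^2]$.

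We have $|A|(X)\le C\varepsilon^{-\alpha}$, and $\mathbf E|A|(X)\le C$ by Lemma 10. Every atom of $A$ has size at most $C\varepsilon^d$. Also
$$A(X)^2=\int\big(2A(\{x'\succ x\})+A(\{x\})\big)\,A(dx). \tag{11}$$
The atom term contributes $O(\varepsilon^d)$ in expectation. For the other term, apply Fubini in $(z,b)$. At each of the stopping points $x$ defining $A$, we may then replace $A(\{x'\succ x\})$ by its conditional expectation given $\mathcal F_x$.

Choose $k=\lceil C\log(1/\varepsilon)\rceil$ so that the bound in (7) is at most $\varepsilon^5$. Points that are not $k$-good contribute at most $C\varepsilon^{5-2\alpha}\le C\varepsilon$. For a $k$-good $x$, split $A(\{x'\succ x\})$ according to the centre $w$ of the disc that produces the mass.

*Centres $w\in H_x$ with $\operatorname{dist}(w,\partial H_x)>\sqrt\varepsilon$.* Every point of $X\cap B(w,\varepsilon)$ comes after $x$. By Lemma 5, Koebe distortion and Proposition 7, each of the two terms defining $A$ has conditional mean density $F(w)G_x(w)(1+O(\varepsilon^c))$. The main terms cancel. By Lemma 9, what remains is at most $C\varepsilon^c\int_{L_1}G_x\le C\varepsilon^ck$.

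*All other centres.* Such a $w$ contributes only if $B(w,\varepsilon)$ meets $X\cap L_{2\sqrt\varepsilon}$. Their total contribution is at most $C\varepsilon^d\mathcal N_\varepsilon(X\cap L_{2\sqrt\varepsilon})$. By Lemma 9, its conditional mean is at most $C\varepsilon^{d/2}k$.

So $|\mathbf E[A(\{x'\succ x\})\mid\mathcal F_x]|\le C\varepsilon^c$ at good points. Insert this in (11) and use $\mathbf E|A|(X)\le C$. ∎

### Proof of Theorem 2

*Convergence.* Let $F\ge0$ be continuous with compact support. By scaling, Proposition 11 applies to $F$. So $m^X_\varepsilon(F)$ is Cauchy in $L^2$ with a power rate. It therefore converges a.s. along $\varepsilon=r^n$ for every rational $r\in(1/2,1)$, always to the same limit.

Since $\varepsilon^\alpha m_\varepsilon^X(F)$ is increasing in $\varepsilon$, letting $r\uparrow1$ gives a.s. convergence as $\varepsilon\to0$. A countable family of test functions gives a.s. vague convergence to a measure $\nu$ carried by $X$. Lemma 10 gives convergence in every $L^p$.

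*Frostman bound and intensity.* By Fatou's lemma, the tail bound of Lemma 10 also holds for the $\nu$-mass of open discs. For each dyadic $\delta$, cover $B(0,1)$ by $O(\delta^{-2})$ discs of radius $\delta$, and take $k=C\log(1/\delta)$. Borel–Cantelli and scaling give the Frostman bound. In particular $\nu(\mathbb R)=\nu(\{0\})=0$. Proposition 7 now gives $\mathbf E\nu=\hat c\,G\,dz$.

*Support.* Let $E$ be the event that $\nu$ charges every neighbourhood of $0$. By scaling, $E=\{\nu\ne0\}$ a.s., so $\mathbf P(E)>0$. Let $x$ be the first point of $X$ with $|x|\ge1$. Then $E\in\mathcal F_x$.

Let $E'$ be the corresponding event for the pair regenerated at $x$. It is independent of $E$, has the same probability, and implies $\nu\ne0$. So $\mathbf P(E)=\mathbf P(E\cap E')=\mathbf P(E)^2$, and $\mathbf P(E)=1$. Regenerating at the first point of $X$ in each rational disc shows that $\operatorname{supp}\nu=X$. ∎

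### Proof of Theorem 3 for $X$

Let $\mu$ be nonzero. By Proposition 11, $M_\varepsilon^\mu(F)\to\nu(F)/\hat c$ in $L^2$. For $F\ge0$ we have
$$M^\mu_\varepsilon(F)\le c_\mu^{-1}\varepsilon^{-2}\int F(z)\mu(B(z,\varepsilon))\,dz .$$
Hence almost surely
$$\mu(O)\ge\frac{c_\mu}{\pi\hat c}\,\nu(O)\qquad\text{for all open }O\subset\mathbb H. \tag{12}$$

Let $Z$ be the relatively closed set of intersection points all of whose neighbourhoods have infinite $\mu$-mass. Giving infinite mass to each point of $Z$ is a rule. If this rule is nonzero, then (12) and the full support of $\nu$ force $Z=X\cap\mathbb H$ a.s. This is the second alternative.

Otherwise $\mu$ is a.s. locally finite on $\mathbb H$. Let $c_*<\infty$ be the largest constant with $\mu\ge c_*\nu$ a.s. Then $(\mu-c_*\nu)^+$ is a rule. If it were nonzero, (12) would contradict the maximality of $c_*$. So $\mu=c_*\nu$. ∎

## 6. Cut points, double points and pivotal points

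Now let $\kappa=16/\kappa'\in(2,4)$. Regularity and the conclusion of Theorem 3 are local, conformally invariant properties of a pair of arcs. The reductions below use only conditioning, restriction and conformal maps. They therefore prove Theorem 1 and the rest of Theorem 3 together.

We use three further known results. The notation $\mathrm{SLE}_\kappa(\rho_L;\rho_R)$ means force points at $0^-$ and $0^+$.

**(D) Duality and reversibility** [MS1, Theorem 1.4 and §7; MS3]. Chordal $\mathrm{SLE}_{\kappa'}$ is reversible. Its left boundary is an $\mathrm{SLE}_\kappa(\kappa-4;\kappa/2-2)$. Given the left boundary, the curve has a conformally invariant law in the domain to its right, and the right boundary is an $\mathrm{SLE}_\kappa(-\kappa/2;\kappa-4)$ there. The mirror statements also hold.

**(M) Multichordal SLE** [AMY, Theorem 1.3]. Fix distinct boundary points and a planar pairing. There is a unique law on chords such that each chord, given the others, is a chordal $\mathrm{SLE}_{\kappa'}$ in a component of their complement. This law is conformally invariant.

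**(E) Partial exploration** [AMY, Theorem 1.6 and §1.2.2]. Take a nested $\mathrm{CLE}_{\kappa'}$, or a chordal $\mathrm{SLE}_{\kappa'}$ with independent nested CLEs in its complementary components. For discs $U\Subset U'\Subset D$, reveal the maximal segments of loops and chords that meet $D\setminus U'$ and avoid $U$. Given these segments and the pairing of their loose ends, the chords joining those ends form a multichordal $\mathrm{SLE}_{\kappa'}$ in the unexplored component containing $U$.

### 6.1 Changing the outer weights

Let $\rho_0\in(-2,0)$ satisfy $\rho+2\rho_0+4\ge\kappa/2-2$. Under $\mathbf P$, add the flow lines from $0$ of the fields $h+(\rho_0+2)\ell$ and $h-(\rho+\rho_0+4)\ell$. They lie to the left of $\eta_1$ and to the right of $\eta_2$, respectively. By the assumed inequality they meet only at $0$ and $\infty$.

Let $\varphi$ map $\mathbb H$ conformally onto the domain between them, fixing $0$ and $\infty$. By [MS1, §7], the pair $(\gamma_1,\gamma_2)=\varphi^{-1}(\eta_1,\eta_2)$ is independent of $\varphi$, and
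$$\gamma_1\sim\mathrm{SLE}_\kappa(\rho_0;\rho+2+\rho_0),\qquad\gamma_2\mid\gamma_1\sim\mathrm{SLE}_\kappa(\rho;\rho_0),\qquad\gamma_1\mid\gamma_2\sim\mathrm{SLE}_\kappa(\rho_0;\rho). \tag{13}$$
By Theorem 2, $\gamma_1\cap\gamma_2\cap\mathbb H$ is a.s. regular.

### 6.2 Cut points

Take $\rho=-\kappa/2$ and $\rho_0=\kappa-4$. Then $d=d_{\rm cut}$. By (D), the pair (13) has the law of the two boundaries of $\mathrm{SLE}_{\kappa'}$. This proves regularity in Theorem 1(a).

Fix a compact $S\subset\mathbb H$. With positive probability, $\varphi$ is bounded and bi-Lipschitz near $S$ with fixed constants. Independence and Lemma 10 then show that $\varepsilon^d\mathcal N_\varepsilon(\gamma_1\cap\gamma_2\cap S)$ is bounded in every $L^p$. This completes (a).

### 6.3 Two chords

Take $\rho=\kappa-4$ and $\rho_0=\kappa/2-2$. Then $d=d_{\rm piv}$, and the curves in (13) do not hit $\mathbb R\setminus\{0\}$.

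To the left of $\gamma_1$, sample $\eta_1'$ from the conditional law of an $\mathrm{SLE}_{\kappa'}$ given its right boundary. Independently, to the right of $\gamma_2$, sample $\eta_2'$ from the conditional law given its left boundary. By (13) and (D), each $\eta_i'$, given the other, is a chordal $\mathrm{SLE}_{\kappa'}$ between $0$ and $\infty$ in its complementary component. Also $\eta_1'\cap\eta_2'=\gamma_1\cap\gamma_2$.

We now separate the endpoints. Reveal $\eta_1'$ from $0$ until it exits the unit disc. Then reveal the rest backwards from $\infty$. Consider the component adjacent to $\mathbb R_+$ of the complement of the two revealed pieces. Mark it by the two ends of $\mathbb R_+$ and the two tips.

The modulus of this quadrilateral varies continuously until the backward piece reaches the first tip or separates it from $\mathbb R_+$. At the start, the second tip coincides with $\infty$. At the end, the two tips collide in uniformizing coordinates. These are the two opposite degenerations, so every modulus is attained.

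Stop at a prescribed modulus. By reversibility and the Markov property, the middle part of $\eta_1'$ and the curve $\eta_2'$ have the resampling property in (M). Inside the quadrilateral their intersection agrees with $\gamma_1\cap\gamma_2$. Thus, **for every bichordal $\mathrm{SLE}_{\kappa'}$, the interior intersection of the two chords is a.s. regular of dimension $d_{\rm piv}$.**

### 6.4 Many chords

Let $\eta_1',\dots,\eta_n'$ be a multichordal $\mathrm{SLE}_{\kappa'}$ in the unit disc $\mathbb D$. Let $\Omega_i$ be the component in which $\eta_i'$ is resampled.

We first show that a.s. no interior point lies on three chords, say $\eta'_1,\eta'_2,\eta'_3$. If one of them separates the other two in the pairing, those two are disjoint, since otherwise their union would disconnect its endpoints. So assume that each has one side facing the other two.

For $i=1,2$, let $O_i\subset\Omega_i$ be the region behind the facing outer boundary of $\eta'_i$. By (D), this boundary has weight $\kappa/2-2$ on its back side, so it does not touch the back of $\Omega_i$. Hence $O_i$ is connected, and its closure contains $\eta_i'$.

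The domains $O_1,O_2,\Omega_3$ are disjoint and have locally connected boundaries. Each borders $\partial\mathbb D$ along an arc. Every point of
$$T=\eta_1'\cap\eta_2'\cap\partial\Omega_3\cap\mathbb D$$
is accessible from all three. Two points of $T$, together with a point outside $\overline{\mathbb D}$, would give a planar embedding of $K_{3,3}$. So $T$ has at most one point.

The set $T$ is determined by the chords other than $\eta_3'$. By Beurling's theorem, the prime ends of $\Omega_3$ over one point form a set of zero capacity, hence of dimension zero. Away from its endpoints, $\mathrm{SLE}_{\kappa'}$ hits a boundary interval of length $r$ with probability $O(r^{8/\kappa'-1})$. So $\eta_3'$ a.s. misses $T$, as claimed.

A common interior point of two chords is therefore interior to a component of the complement of the other chords. Given those other chords, the two form a bichordal SLE in that component, by (M). By §6.3, the interior intersection of any two chords is regular.

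### 6.5 Proof of Theorem 1(b) and (c)

Apply (E) and §6.4 simultaneously to all pairs of rational discs $U\Subset U'$.

Consider two or three distinct visits to a point $x\in D$, by the SLE curve or by CLE loops. Choose $x\in U\Subset U'$ so small that every curve involved leaves $U'$, and leaves it between any two of these visits. The visits then lie on distinct chords of the partial exploration. By §6.4, three visits are impossible.

So a point $x$ of any set in (b) or (c) is visited exactly twice. By continuity, near $x$ that set equals the intersection of arbitrarily short arcs around the two visits. Hence it equals, near $x$, the intersection of the two corresponding chords, which is regular by §6.4. This completes Theorems 1 and 3. ∎

### 6.6 Proof of Corollary 4

The measures of [CL] are built from the two outer boundaries meeting at the point. One takes the quantum local time on their intersection, averages over a zero-boundary free field, and corrects by a power of the conformal radius.

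The locality and conformal covariance of this construction are verified in [CL, §§5.2 and 6.1]. Setting it to zero near points where the defining limits do not exist makes it a rule. It is nonzero. The finiteness statements in those sections exclude the second alternative of Theorem 3; for cut points see also [KMS, Proposition 3.1].

Each measure is therefore a deterministic multiple of Minkowski content. Finite energy follows from the Frostman bound. ∎
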